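\documentclass{article}
\usepackage{amsthm,amssymb,amsmath,enumerate,geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bbV}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calO}{\mathcal O}
\newcommand{\calG}{\mathcal G}
\newcommand{\calE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\e}{\mathbf e}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\Br}{Br}
\newcommand{\hBr}{\widehat{\Br}}
\DeclareMathOperator{\End}{End}
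\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}

\title{Supersingular formal Brauer groups and $p$-adic Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the formal Brauer group of a $p$-adic K3 surface with supersingular reduction: it is a dilatation of the $p$-divisible group attached to the Hodge--Tate period, by a radius that we compute. We deduce a closed formula for the exact order to which a line bundle on the special fibre lifts. The same formula gives the intersection multiplicity of any horizontal curve with a special divisor at a supersingular point of a smooth GSpin Shimura variety. This extends Gross's formula for quasi-canonical liftings to points without complex multiplication, with no restriction on the prime or the ramification.
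\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we solve the following lifting problem. Let $K$ be a complete discretely valued field of characteristic zero, with uniformizer $\pi$, absolute ramification index $e_K$, and algebraically closed residue field $k$ of characteristic $p$. Let $X$ be a K3 surface over $\calO_K$ whose special fibre is supersingular. Given a line bundle on $X_k$, what is the largest $n$ such that it lifts to $\calO_K/\pi^n$? For special endomorphisms of Kuga--Satake abelian schemes, the same question asks for the intersection multiplicity of a horizontal curve with a special divisor on a GSpin Shimura variety.

Crystalline deformation theory gives an answer only in the range of divided powers, or after passing to a power of the line bundle \cite{BO}. Exact answers beyond this range are known in special situations: see \cite{Gross} for quasi-canonical liftings, \cite{Howard, AGHM} for points with complex multiplication by a maximal order, and \cite{Li} for an integral formula on Lubin--Tate towers. In general, the obstruction is a point of the formal Brauer group $\hBr(X)$. When the special fibre has finite height, this is a $p$-divisible group whose Tate module lies in the \'etale cohomology of the generic fibre \cite{AM, IIK}. In the supersingular case it is not $p$-divisible, and to our knowledge neither the group nor the lifting length had been determined in terms of periods.

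Our answer is phrased in terms of the following objects, which are defined precisely in Sections \ref{sec:prelim}--\ref{sec:main}. Let $C$ be the completed algebraic closure of $K$, with $v(p)=1$.
\begin{itemize}
\item The lattice $L = H^2_{\text{\'et}}(X_C,\Z_p(1))$, the space $V = L[1/p]$, and the Hodge--Tate line $\fg = H^2(X_C,\calO) \subset V\otimes C$. By Scholze--Weinstein \cite{SW}, the pair $(L,\fg)$ defines a one-dimensional $p$-divisible group $G$ over $\calO_C$. Let $G^0$ be its formal group and $L^0 = T_pG^0 \subset L$.
\item The universal cover $\tG$ of $G$, with its natural valuation $\nu\colon \tG \to [0,\infty]$. It contains both $V$ and the space $\bbV = H^2_{\mathrm{cris}}(X_k/W(k))[1/p]^{\varphi=p}$.
\item The least $\tau_0>0$ such that the form $(x,x')-(y,y')$ is $\Z_p$-valued on
\[ \{ (x,y)\in \bbV\oplus V \mid \nu(x-y)>\tau_0 \}. \]
\end{itemize}
For $x \in \bbV$ and a Schwartz function $\phi$ on $V$, we define a Green function
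\begin{equation}
g(x,\phi) = \int \phi(y)\, \max\big(0,\ \nu(x-y)-\tau_0\big)\, dy .
\end{equation}
The integrand is supported on a coset of $L^0[1/p]$, and the measure gives $L^0$ volume one.

\begin{theorem}\label{thm:intro}
Let $X/\calO_K$ be a K3 surface with supersingular special fibre.
\begin{enumerate}[(i)]
\item Over $\calO_C$, the group $\hBr(X)$ has formal group law $c^{-1}G^0(cS,cS')$, where
\[ v(c) = \int_{L^0} \min(\tau_0,\nu(y))\,dy. \]
\item A line bundle on $X_k$ with Chern class $x\in\bbV$ lifts to $\calO_K/\pi^n$ if and only if
\[ n \le e_K\cdot g(x,1_L). \]
\end{enumerate}
\end{theorem}

The formula in (ii) also holds for special endomorphisms, at every supersingular point of the GSpin Shimura variety of a lattice that is self-dual at $p$ (Theorem \ref{thm:gspin}). The distribution $g(x,\cdot)$ does not depend on $L$, so it computes the lengths throughout an isogeny class at once. As a further application, we count the $p$-torsion Brauer classes with non-constant evaluation on a K3 surface with supersingular reduction (Corollary \ref{cor:wild}); their existence was proved recently by Ambrosi, Newton and Pagano \cite{ANP}.

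Rigid analytic groups of the same kind as the generic fibre of $G$ occur in Gerth's work on analytic Brauer groups \cite{Ge1,Ge2}. Our concern is to locate the integral object $\hBr(X)$ inside such a group. We first use Artin--Hasse exponentials to show that it is an open subdisc. We then find the radius, without computing any deformation locus, by showing that it is the point at which the quadratic form ceases to be integral. The argument applies to an abstract Breuil--Kisin--Fargues module, and the geometric cases are derived in the last section.

\section{Preliminaries}\label{sec:prelim}

\subsection{Period rings}
Let $C$ be a complete algebraically closed extension of $\Q_p$, with maximal ideal $\m\subset\calO_C$, residue field $k$ and tilt $C^\flat$. Set $A = W(\calO_{C^\flat})$ and $J = W(\m^\flat)$. A bar denotes reduction along $A\to A/J = W(k)$. Fix $\epsilon = (1,\zeta_p,\dots)\in \calO_{C^\flat}$, use it to trivialize Tate twists, and put
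\begin{equation}
\mu = [\epsilon]-1,\qquad \mu_1=\varphi^{-1}(\mu),\qquad \xi = \mu/\mu_1,\qquad \xi_j=\varphi^j(\xi),\qquad t=\log[\epsilon].
\end{equation}
Let $B$ be the Fargues--Fontaine ring, the completion of $A[1/p,1/[p^\flat]]$ for the multiplicative norms $|\sum [a_i]p^i|_\rho = \sup |a_i|\rho^i$, $0<\rho<1$, and let $\theta\colon B\to C$ be Fontaine's map. We use the following standard facts; see \cite{FF} and \cite[\S3]{BMS1}.
\begin{enumerate}[(P1)]
\item The element $\xi_j$ generates the kernel of $\theta\varphi^{-j}$, in $A$ and in $B$. The element $t$ has a simple zero at each $\xi_j$, and is divisible by each $\varphi^i(\mu)$. Principal ideals of $B$ are closed, so a limit in $t^{-n}B$ of elements regular at $\xi_j$ is regular at $\xi_j$.
\item The map $u\mapsto\log[u]$ is a topological isomorphism $1+\m^\flat\to B^{\varphi=p}$. A $\varphi$-invariant element of $B[1/t]$ that is regular at $\xi$ lies in $\Q_p$.
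\item An element of $A$ that vanishes at $\xi_{-j}$ for all $j\geq 1$ is divisible by $\mu_1$. Moreover $\mu$ is a unit of $W(C^\flat)$, and $A[1/p]\cap W(C^\flat)=A$.
\item We have $|\xi_j|_\rho\geq\rho$, and $|\varphi^i(a)|_\rho\to 0$ as $i\to\infty$ for $a\in J$.
\end{enumerate}
Define
\begin{equation}
\e\colon t^{-1}B^{\varphi=p}\to 1+\m,\qquad \e(t^{-1}\log[u]) = u^\sharp .
\end{equation}
This is a continuous surjection with kernel $\Z_p$, and $\log\e(w)=\theta(tw)$.

\begin{lemma}\label{lem:AH}
\begin{enumerate}[(i)]
\item If $z\in W(C^\flat)^m$ and $\varphi(z)-Mz\in A^m$ for some $M\in M_m(A)$, then $z\in A^m$.
\item The map $1-\varphi\colon \mu_1^{-1}A\to\mu^{-1}A$ is surjective, with kernel $\Z_p$.
\item For $\beta\in\mu^{-1}A$, the series
\[ E_\beta(S) = \exp\Big(\sum_{i\geq0}\theta(t\varphi^i\beta)\,S^{p^i}\Big) \]
lies in $1+S\calO_C[[S]]$. If $s\in\m^\flat$, and $z\in\mu_1^{-1}A$ satisfies $(1-\varphi)z=[s]\beta$, then
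\[ \e\Big(\sum_{i\geq0}\varphi^i([s]\beta)-z\Big) = E_\beta(s^\sharp). \]
\end{enumerate}
\begin{proof}
(i) Modulo $p$ we have $|z|^p\le\max(1,|z|)$, so $z=z_0+pz_1$ with $z_0\in A^m$. By (P3), $z_1$ satisfies the same hypothesis, and we iterate.

(ii) After clearing denominators, the map is $\xi-\varphi\colon A\to A$, which is surjective modulo $p$. The kernel is $W(C^\flat)^{\varphi=1}=\Z_p$.

(iii) Write $\beta=a/\mu$. In $B^+_{dR}$ we have $\varphi^i\mu=\exp(p^it)-1$, so $\theta(t\varphi^i\beta)=p^{-i}\theta(\varphi^ia)$. By Dwork's lemma, $\exp(\sum p^{-i}\varphi^i(a)S^{p^i})$ has coefficients in $A$, which proves the first claim. Let $U\in 1+[s]A$ be its value at $S=[s]$, and choose $u\in1+\m^\flat$ with $u^\sharp=\theta(U)=E_\beta(s^\sharp)$. Then $U/[u]=1+\xi a'$ with $a'\in A$, and reducing modulo $J$ shows that $a'\in J$.

The series $\sum\varphi^i([s]\beta)$ converges in $t^{-1}B$, because $|\varphi^i\mu|_\rho\geq\rho^i|\mu|_\rho$. We must show that the $\varphi$-invariant element
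\begin{equation}
\delta := \sum_i\varphi^i([s]\beta)-z-\frac{\log[u]}t
= \sum_i\varphi^i([s]a)\Big(\frac1{\varphi^i\mu}-\frac1{p^it}\Big)+\frac{\log(1+\xi a')}{t}-z
\end{equation}
lies in $\Z_p$. Each bracket is regular at $\xi$, with value $-1/2$. Hence $\delta\in\Q_p$ by (P2), and
\[ \delta=\theta(\delta) = -\frac12\sum_i\theta\varphi^i([s]a)+\frac{\theta(a')-\theta(\mu_1z)}{\zeta_p-1}. \]
The reduction $\bar z'$ of $z'=\mu_1z$ satisfies $p\bar z'=\varphi(\bar z')$, so $z'\in J$. Since $\theta(J)\subset\m$, we get $\delta\in\Q_p\cap(\zeta_p-1)^{-1}\m=\Z_p$. This includes the case $p=2$.
\end{proof}
\end{lemma}

\subsection{One-dimensional $p$-divisible groups}\label{sec:pdiv}
Let $L$ be a finite free $\Z_p$-module, let $V=L[1/p]$, and let $\fg\subset V\otimes C$ be a line. By \cite[Theorem B and \S5.2]{SW} and \cite{Fa2}, there is a one-dimensional $p$-divisible group $G$ over $\calO_C$, with Tate module $L$, whose generic fibre is the closed analytic subgroup
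\begin{equation}
\calG=\{q\in L\otimes\widehat{\mathbb G}_m^{\mathrm{an}}\mid \log q\in\fg\}.
\end{equation}
We write its group law additively. Set
\begin{equation}
\tG=\{w\in V\otimes t^{-1}B^{\varphi=p}\mid\theta(tw)\in\fg\}.
\end{equation}
The map $\e_L=1\otimes\e\colon\tG\to\calG(C)$ is surjective with kernel $L$, and $w\mapsto(\e_L(p^{-n}w))_n$ identifies $\tG$ with the universal cover of $G$.

Let $G^0$ be the connected part of $G$, with height $h$ and coordinate $T$. Put $L^0=T_pG^0$ and $V^0=L^0[1/p]$. For $q\in\calG(C)$, set $v_G(q)=v(T(q))$ if $q\in G^0(\calO_C)$, and $v_G(q)=0$ otherwise. Define
\begin{equation}
\nu(w)=\lim_{n\to\infty}p^{nh}\,v_G(\e_L(p^{-n}w)),\qquad w\in\tG,
\end{equation}
and write
\[ \calG(r)=\{q\mid v_G(q)>r\},\qquad \tG(\tau)=\{w\mid\nu(w)>\tau\}. \]
The next lemma shows that the limit exists and that $\tG(0)$ is the universal cover of $G^0$. It follows that $\{y\in V\mid\nu(w-y)>0\}$ is a coset of $V^0$ for each $w\in\tG$. We integrate over this coset using the Haar measure $dy$ that gives $L^0$ volume one. Finally, set
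\begin{equation}
\psi(\tau)=\int_{L^0}\min(\tau,\nu(y))\,dy .
\end{equation}
This is the Herbrand function of the ramification filtration of $G^0$, cf.\ \cite{Fa1}.

\begin{lemma}\label{lem:herbrand}
\begin{enumerate}[(i)]
\item The limit $\nu(w)$ exists, and is finite for $w\ne0$. We have $\nu(w+w')\geq\min(\nu(w),\nu(w'))$, and $\nu(\lambda w)=|\lambda|^{-h}\nu(w)$ for $\lambda\in\Q_p^\times$.
\item The function $\psi$ is an increasing homeomorphism of $(0,\infty)$. For $\tau>0$, we have $\e_L(\tG(\tau))=\calG(\psi(\tau))$ and
\[ \max\big(0,\,v_G(\e_L(w))-\psi(\tau)\big)=\int 1_L(y)\max(0,\nu(w-y)-\tau)\,dy. \]
\item Replacing $L$ by another lattice in $V$ multiplies $\nu$ by a constant and divides $dy$ by the same constant.
\end{enumerate}
\begin{proof}
Weierstrass preparation for $[p^n](T)$ gives
\begin{equation}\label{eqn:weierstrass}
v_G(p^nq)=\sum_{q'\in G^0[p^n]}v_G(q-q'),\qquad q\in G^0(\calO_C).
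\end{equation}
Let $\delta>0$ be the least valuation of a point of $G^0[p]$. Then $v_G(pq)=p^hv_G(q)$ if $v_G(q)<\delta$, and $v_G(pq)\geq v_G(q)+\delta$ otherwise. If some $\e_L(p^{-n}w)$ lies outside $G^0$, then $\nu(w)=0$. If they all lie in $G^0$ and $w \neq 0$, the sequence defining $\nu(w)$ is eventually constant and positive; when $\e_L(w)\neq0$, it is constant for $n>v_G(\e_L(w))/\delta$. Part (i) follows.

Let $w\in\tG(0)\smallsetminus L^0$. Applying \eqref{eqn:weierstrass} to $q=\e_L(p^{-n}w)$, with $n$ in the range just found, gives
\[ v_G(\e_L(w))=\int_{L^0}\nu(w-y)\,dy. \]
For $w\in L^0$, both sides are infinite. By compactness, we may translate $w$ by $L^0$ so that $\nu(w)$ is maximal. Then $\nu(w-y)=\min(\nu(w),\nu(y))$ for $y \in L^0$, so $v_G(\e_L(w))=\psi(\nu(w))$. The function $\psi$ is continuous, strictly increasing and unbounded by the homogeneity of $\nu$, and (ii) follows for $w\in L+\tG(0)$. For other $w$, both sides of the formula vanish.

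For (iii), an inclusion $L'\subset L$ induces an isogeny of formal groups of degree $[L^0:L'^0]$, which multiplies small valuations by this degree.
\end{proof}
\end{lemma}

\section{Description of the data}\label{sec:data}

\subsection{Breuil--Kisin--Fargues modules}
We fix a finite free $A$-module $N$, a perfect symmetric bilinear form $(\cdot,\cdot)$ on $N$, and a $\varphi$-semilinear bijection
\[ F\colon N[1/\xi_{-1}]\to N[1/\xi],\qquad (Fn,Fn')=\varphi(n,n'). \]
Put $N^+=N+FN$. We assume the following.
\begin{enumerate}[(a)]
\item $FN\subset\xi^{-1}N$, and $N^+/N$ is a direct summand of rank one of the $\calO_C$-module $\xi^{-1}N/N$.
\item All slopes of the isocrystal $\bar N[1/p]$ are zero.
\end{enumerate}
By (a), the module $N^+$ is free. We fix an element $b_0\in FN$ that generates $N^+/N$. Set
\begin{equation}
L=(N\otimes W(C^\flat))^{F=1},\qquad V=L[1/p],\qquad P=\bar N^{F=1},\qquad \bbV=P[1/p].
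\end{equation}
Then $L\otimes W(C^\flat)=N\otimes W(C^\flat)$, so $L$ is self-dual. By (b), the space $\bbV$ spans $\bar N[1/p]$.

Let $\Phi$ be the matrix of $F$ in a basis of $N$. By self-duality, $\xi\Phi^{-1}$ has entries in $A$. The coordinate vector of $y\in L$ satisfies $\varphi(\mu_1y)=\xi\Phi^{-1}\mu_1y$, so Lemma \ref{lem:AH}(i) gives the first of the inclusions
\begin{equation}\label{eqn:bounds}
\mu_1L\subset N,\qquad N\subset L\otimes\mu_1^{-1}A,\qquad N^+\subset L\otimes\mu^{-1}A.
\end{equation}
The second follows by duality, and the third from (a). From now on we view $N$ and $N^+$ inside $V\otimes t^{-1}B$, where $F$ becomes $\varphi$. Condition (a) also gives
\begin{equation}\label{eqn:poles}
\varphi^iN^+\subset(\xi_1\cdots\xi_i)^{-1}N^+\subset(\xi\xi_1\cdots\xi_i)^{-1}N.
\end{equation}
As $\theta(\mu_1)\neq0$, the modules $N$ and $L$ span the same $B_{dR}^+$-lattice. Thus $\theta(tb_0)$ spans a line $\fg\subset V\otimes C$, the \emph{Hodge--Tate line}, and $\theta(t\varphi^iN^+)\subset\fg$ for all $i\geq0$. We apply the notation of Section \ref{sec:pdiv} to $(L,\fg)$.

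\subsection{Crystalline periods}

\begin{lemma}\label{lem:sigma}
\begin{enumerate}[(i)]
\item For $b\in JN^+[1/p]$, the series $\Sigma(b)=\sum_{i\geq0}\varphi^ib$ converges in $V\otimes t^{-1}B$, and $\theta(t\Sigma(b))\in\fg$. The set $\Sigma(JN^+)$ is bounded.
\item Let $x\in\bbV$, and let $n\in N[1/p]$ lift $x$. The element
\[ \lim_i\varphi^in=n+\Sigma((\varphi-1)n) \]
lies in $\tG$ and depends only on $x$. This defines an isometric embedding $\bbV\subset\tG$.
\item If $z\in L\otimes\mu_1^{-1}A[1/p]$ lies in $N[1/p]+\Sigma(JN^+[1/p])$, then $z\in N[1/p]$.
\end{enumerate}
\begin{proof}
Choose a basis of $N[1/p]$ lifting a basis of $\bbV$; this is possible by the theory of elementary divisors over $W(k)$. The matrix $\Phi$ of $\varphi$ in this basis lies in $1+\xi^{-1}M_m(J[1/p])$. By (P4), we have $|\varphi^i\Phi|_\rho\le1$ for large $i$, so the products $\Phi\varphi(\Phi)\cdots\varphi^i(\Phi)$ are bounded for each $\rho$. Hence $\bigcup_i\varphi^iN^+$ is bounded, and (i) follows from (P4).

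In (ii), we have $(\varphi-1)n\in JN^+[1/p]$, and the limit vanishes if $\bar n=0$. Moreover $\varphi^i(n,n')$ tends to $(x,x')$, because $(n,n')-(x,x')\in J[1/p]$.

For (iii), let $n'\in N$. By \eqref{eqn:poles} and (P1), the element $(z,n')\in\mu_1^{-2}A[1/p]$ is regular at $\xi_{-j}$ for every $j\geq1$. Applying (P3) twice gives $(z,n')\in A[1/p]$, and we conclude by self-duality.
\end{proof}
\end{lemma}

The next lemma is not needed for the proof of the main theorem. It shows that the formulas there depend only on $L$, its bilinear form, and the line $\fg$.

\begin{lemma}\label{lem:intrinsic}
We have $\{w\in\tG\mid(w,w)\in\Q_p\}=V\cup\bbV$ and $V\neq\bbV$. In particular, $\bbV$ is determined by the quadratic space $V$ and the line $\fg$.
\begin{proof}
Consider the distinct self-dual lattices $\Xi=N\otimes B^+_{dR}=V\otimes B^+_{dR}$ and $\Xi'=\varphi N\otimes B^+_{dR}$. As in the previous proof, $(\bbV,N)$ is regular at $\xi_{-1}$, so $(\bbV,\varphi N)$ is regular at $\xi$. Therefore $\bbV\otimes B_{dR}^+=\Xi'$, and $V\ne\bbV$.

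Write $w\in\tG$ as $\alpha b_0+n$, with $\alpha\in B^+_{dR}$ and $n\in\Xi$. Then $(w,w)\equiv2\alpha(b_0,n)$ modulo $B^+_{dR}$. If this is regular, then either $\theta(\alpha)=0$ and $w\in\Xi$, or $(b_0,n)$ is regular. In the second case $n$ pairs integrally with $\Xi'=B^+_{dR}b_0+\Xi\cap\Xi'$, so $w\in\Xi'$. By (P2), $w$ lies in $V$ or in $\bbV$.
\end{proof}
\end{lemma}

\section{Formal groups and Green functions}\label{sec:main}
We keep the data of Section \ref{sec:data}, and define
\begin{equation}
\Br(N):=JN^+/(1-\varphi)JN,\qquad \sigma\colon P\to\Br(N),\quad\sigma(\bar n)=(\varphi-1)n.
\end{equation}
In the geometric examples, $\sigma(x)$ is the obstruction to lifting $x$. We first identify $\Br(N)$ with a disc in $\calG$, and then bound its radius from both sides.

\subsection{The period map $\iota$}
For $b\in JN^+$, Lemma \ref{lem:AH}(ii) and \eqref{eqn:bounds} provide a solution of
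\begin{equation}\label{eqn:z}
(1-\varphi)z=b,\qquad z\in L\otimes\mu_1^{-1}A,
\end{equation}
which is unique modulo $L$. Then $\Sigma(b)-z\in\tG$, and we set
\begin{equation}
\iota(b)=\e_L(\Sigma(b)-z).
\end{equation}
If $b=(1-\varphi)n$ with $n\in JN$, we may take $z=n=\Sigma(b)$. Hence $\iota$ is a homomorphism $\Br(N)\to\calG(C)$. In the same way, Lemma \ref{lem:sigma}(ii) gives
\begin{equation}\label{eqn:iota sigma}
\iota(\sigma(x))=\e_L(x),\qquad x\in P.
\end{equation}

\begin{lemma}\label{lem:glue}
Suppose that $x-y=\Sigma(b)-z$, with $x\in\bbV$, $y\in V$, $b\in JN^+$ and $z$ as in \eqref{eqn:z}. Then $n=y-z$ lies in $N[1/p]$, and $\bar n=x$. Consequently $\iota$ is injective, and if $x\in\bbV$ and $\e_L(x)$ lies in the image of $\iota$, then $x\in P$.
\begin{proof}
We have $n=x-\Sigma(b)$, so $n\in N[1/p]$ by Lemma \ref{lem:sigma}(iii). Since $(\varphi-1)n=b$, the reduction $\bar n$ lies in $\bbV$, and its image in $\tG$ is $n+\Sigma(b)=x$.

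If $\e_L(x)=\iota(b)$, we may take $y\in L$. Then $n\in N$ by (P3), so $x\in P$. If moreover $x=0$, then $n\in JN$, and $b$ vanishes in $\Br(N)$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:disc}
For each $b\in N^+$ there is a series $f_b\in S\calO_C[[S]]$ such that, for $s\in\m^\flat$, the point $\iota([s]b)$ lies in $G^0$ and has coordinate $f_b(s^\sharp)$. Put $c=f_{b_0}'(0)$ and $r=v(c)$.
\begin{enumerate}[(i)]
\item We have $c\neq0$ and $f_{b_0}\in cS(1+S\calO_C[[S]])$. Thus $f_{b_0}$ is an analytic isomorphism from the open unit disc onto $\calG(r)$.
\item We have $v_G(\iota([s]b))\geq r+v(s^\sharp)$, with equality if $b$ generates $N^+/N$.
\item The map $\iota$ is an isomorphism $\Br(N)\to\calG(r)$, and $r>0$.
\end{enumerate}
\begin{proof}
Apply Lemma \ref{lem:AH}(iii) to the coordinates of $b$ in a basis of $L$. We obtain an analytic map $E_b$ from the open unit disc to $L\otimes\widehat{\mathbb G}_m^{\mathrm{an}}$ with $E_b(s^\sharp)=\iota([s]b)$. Its logarithm $\sum\theta(t\varphi^ib)S^{p^i}$ takes values in $\fg$, so $E_b$ maps to the identity component of $\calG$. We take $f_b=T\circ E_b$.

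(i) As $\theta(tb_0)\neq0$, we have $c\neq0$. By the theory of Newton polygons, it suffices to show that $f_{b_0}(s^\sharp)\neq0$ for $s\neq0$. If not, then by the injectivity of $\iota$ we have $[s]b_0=(1-\varphi)n$ with $n\in JN$, and $n=\Sigma([s]b_0)$. For $n'\in N$, \eqref{eqn:poles} and (P4) give
\[ |(n,n')|_\rho\le\sup_{i \geq 0}|s|^{p^i}\rho^{-i-1}. \]
The right side tends to $|s|$ as $\rho\to1$, so $(n,n')\in[s]A$. Hence $n=[s]n_1$ with $n_1\in N$. But then $b_0=n_1-[s]^{p-1}\varphi(n_1)$ does not generate $N^+/N$.

(ii) Write $b=[a]b_0+n$, with $a\in\calO_{C^\flat}$ and $n\in N$. In $\Br(N)$ we have $[s]b=[as]b_0+[s^p]\varphi(n)$, so
\[ f_b(S)=f_{b_0}(a^\sharp S)+_{G^0}f_{\varphi(n)}(S^p). \]
By induction on $j$, every $f_b$ lies in the ideal $(c,S^{p^j})$. Therefore $f_b\in cS(a^\sharp+S\calO_C[[S]])$, which proves (ii).

(iii) The image of $\iota$ contains $\calG(r)$ by (i). Its preimage $\Omega\subset\tG$ consists of the elements $\Sigma(b)-z$, and is bounded by Lemma \ref{lem:sigma}(i). So $\Omega$ cannot contain the non-zero $\Q_p$-vector space $\tG(0)$, which shows that $r>0$. As $\calG(r)$ is open and $\e_L$ is continuous, we also have $\e_L(p^j\Omega)\subset\calG(r)$ for some $j$. Modulo $p^jJN^+$, every element of $JN^+$ is a finite sum of elements $[s]b$. Part (ii) now shows that the image of $\iota$ lies in $\calG(r)$.
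\end{proof}
\end{proposition}

\subsection{Green functions and the critical radius}
We equip $\bbV\oplus V$ with the form $\langle(x,y),(x',y')\rangle=(x,x')-(y,y')$, and call a subgroup \emph{integral} if this form is $\Z_p$-valued on it. For $\tau>0$, let
\begin{equation}
\Lambda_\tau=\{(x,y)\in\bbV\oplus V\mid\nu(x-y)>\tau\}.
\end{equation}

\begin{definition}
Let $\tau_0=\inf\{\tau>0\mid\Lambda_\tau\text{ is integral}\}$. For $x\in\bbV$ and a non-negative Schwartz function $\phi$ on $V$, set
\begin{equation}
g(x,\phi)=\int_{\tau_0}^\infty\Big(\int_{\nu(x-y)>\tau}\phi(y)\,dy\Big)d\tau=\int\phi(y)\max(0,\nu(x-y)-\tau_0)\,dy .
\end{equation}
\end{definition}

We will see that $0<\tau_0<\infty$. The integral is finite unless $x\in V$ and $\phi(x)\ne0$. By Lemmas \ref{lem:herbrand}(iii) and \ref{lem:intrinsic}, it does not depend on the lattice $L$. The device of writing a lifting length as an incomplete integral of a Schwartz function is due, for CM points, to Sankaran \cite{Sa}.

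Let $\tau_1=\psi^{-1}(r)$. The next two propositions will show that $\tau_1=\tau_0$.

\begin{proposition}\label{prop:integral}
\begin{enumerate}[(i)]
\item Suppose that $y\in V$ lies in $N[1/p]+L\otimes W(C^\flat)$. Let $w\in\tG(\tau_1)$, and use Proposition \ref{prop:disc}(i) to write $w=\Sigma([s]b_0)-z$, with $z$ as in \eqref{eqn:z}. Then $(y,z)\in J[1/p]+W(C^\flat)$. If $w\in L$, then $(y,w)\in\Z_p$.
\item The group $\Lambda_{\tau_1}$ is integral.
\end{enumerate}
\begin{proof}
(i) Since $y=\varphi y$ lies in $\varphi N[1/p]+L\otimes W(C^\flat)$, and $b_0\in\varphi N$, we can write
\[ (y,b_0)=\alpha+\beta,\qquad\alpha\in A[1/p],\quad\beta\in W(C^\flat)\cap\mu^{-1}A[1/p]=\mu^{-1}A. \]
Fix $a\geq0$ with $p^ay\in L$ and $p^a\alpha\in A$. Let $\gamma=\sum_i\varphi^i([s]\alpha)\in p^{-a}J$, and choose $z_\beta\in\mu_1^{-1}A$ with $(1-\varphi)z_\beta=[s]\beta$. The element
\[ \chi=(y,z)-\gamma-z_\beta\in p^{-a}W(C^\flat) \]
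is $\varphi$-invariant, so $\chi\in p^{-a}\Z_p$. We must show that $\chi\in\Z_p$. We have $(y,w)=\sum_i\varphi^i([s]\beta)-z_\beta-\chi$, so Lemma \ref{lem:AH}(iii) gives
\begin{equation}\label{eqn:chi}
\e(\chi)=E_\beta(s^\sharp)\big/\e((y,w)).
\end{equation}

Now let $w$ vary. By Lemma \ref{lem:herbrand}(ii), the point $q=\e_L(p^{-a}w)$ ranges over the open disc $\calG(\psi(p^{-ah}\tau_1))$. The denominator in \eqref{eqn:chi} is the value at $q$ of the character $(p^ay,\cdot)$ of $L\otimes\widehat{\mathbb G}_m^{\mathrm{an}}$, and $s^\sharp=f_{b_0}^{-1}(T(p^aq))$. Thus the right side of \eqref{eqn:chi} is an analytic function of $q$ on a disc. Its values are $p^a$-th roots of unity, and its value at the origin is $1$. So it is identically $1$, and $\chi\in\Z_p$. If $w\in L$, then $s=0$, and \eqref{eqn:chi} gives $(y,w)\in\Z_p$.

(ii) Let $(x,y),(x',y')\in\Lambda_{\tau_1}$, and write $x-y=\Sigma([s]b_0)-z$ and $x'-y'=\Sigma([s']b_0)-z'$. By Lemma \ref{lem:glue}, the elements $n=y-z$ and $n'=y'-z'$ lie in $N[1/p]$ and lift $x$ and $x'$. In particular, (i) applies to both $y$ and $y'$, so
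\[ (n,n')-(y,y')=(z,z')-(y,z')-(y',z)\ \in\ J[1/p]+W(C^\flat). \]
The left side lies in $A[1/p]$, and hence in $J[1/p]+A$ by (P3). Reducing modulo $J$ gives $(x,x')-(y,y')\in\Q_p\cap W(k)=\Z_p$.
\end{proof}
\end{proposition}

For the opposite bound, we consider the dual lattice $P^\vee\subset\bbV$. Since $P$ lies in both of the self-dual lattices $\bar N$ and $F\bar N$, we have
\begin{equation}\label{eqn:chain}
P\otimes W(k)\subset\bar N\subsetneq\bar N^+\subset P^\vee\otimes W(k).
\end{equation}
We will join the points of $P^\vee/P$ by a connected family. This is a version of Artin's observation that the discriminant group of a supersingular K3 surface lies in the identity component of its flat cohomology \cite{Artin}.

\begin{proposition}\label{prop:boundary}
Every $x\in P^\vee$ satisfies $v_G(\e_L(x))\geq r$.
\begin{proof}
Let $b_1,\dots,b_m$ be a basis of $N^+$. Over the perfection of the affine space with coordinates $s_1,\dots,s_m$, the equation
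\[ (1-\varphi)\eta=\sum_i[s_i]\bar b_i,\qquad\eta\in(P^\vee/P)\otimes W, \]
defines a finite \'etale $P^\vee/P$-torsor $Y=\Spec\bar R$; here $W$ is the Witt vector functor. Its fibre at the origin is $P^\vee/P$.

We claim that $Y$ is connected. It suffices to show that each character of $P^\vee/P$ of order $p$ induces a non-trivial torsor. Such a character is $(x',\cdot)$, with $x'\in P^\vee\smallsetminus P$ and $px'\in P$, and the induced torsor is the Artin--Schreier cover
\[ \zeta-\zeta^p=\sum_i s_i\,(px',\bar b_i)\bmod p. \]
The linear form on the right is non-zero, since otherwise $(x',\bar N)\subset W(k)$ and $x'\in\bar N\cap\bbV=P$. So the cover is non-trivial, and $Y$ is the perfection of a smooth connected affine variety.

Next we lift $Y$, and map the lift to $\calG$. Choose a section $k\to\calO_{C^\flat}$, and let $R$ be the perfectoid $C^\flat$-algebra with $R^\circ=\bar R\widehat\otimes_k\calO_{C^\flat}$. Write $A_R=W(R^\circ)$ and $J_R=W(R^{\circ\circ})$, so that $A_R/J_R=W(\bar R)$. Lift the universal $\eta$ to $P^\vee\otimes W(\bar R)$, and then to an element $n\in N\otimes A_R[1/p]$. By \eqref{eqn:chain}, we can write
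\[ (1-\varphi)n=b+b',\qquad b\in N^+\otimes A_R,\quad b'\in J_RN^+[1/p]. \]
The series $\Sigma(b')$ converges, by the estimates in Lemma \ref{lem:sigma}. The equation $(1-\varphi)z=b$ defines a pro-finite \'etale $L$-torsor $R'$ over $R$, and $z\in L\otimes\mu_1^{-1}A_{R'}$ by the argument of Lemma \ref{lem:AH}(i). Set
\[ w=n-\Sigma(b')-z\ \in\ V\otimes t^{-1}B_{R'}^{\varphi=p}. \]
The isomorphism $B_{R'}^{\varphi=p}\simeq1+R'^{\circ\circ}$ holds for any perfectoid $R'$ \cite[Proposition II.2.2]{FS}. So $\e_L(w)$ is a point of $\calG$ over the untilt of $R'$. It is invariant under $L$, and descends to a morphism
\[ q\colon\Spa R^\sharp\to\calG. \]

Consider a $C$-point of $\Spa R^\sharp$ that specializes to the class of $x\in P^\vee$ in $P^\vee/P\subset Y(k)$. At this point, $\bar n=x+\bar n_0$ for some $n_0\in N$. Subtracting $n_0$ from $n$ and from $z$, and $(1-\varphi)n_0$ from $b$, leaves $w$ unchanged. So we may assume that $\bar n=x$, and then $b\in JN^+$. We obtain $w=x+\Sigma(b)-z$, and Proposition \ref{prop:disc}(iii) gives
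\begin{equation}\label{eqn:residue}
q\in\e_L(x)+\calG(r)\qquad\text{on the residue class of }x.
\end{equation}

Since $\bar R$ is a domain, $\Spa R^\sharp$ is connected. By \eqref{eqn:residue} for $x=0$, the map $q$ lands in the identity component, and $f=T\circ q\in R^{\sharp\circ}$ has valuation greater than $r$ on the residue class of $0$. We claim that $v(f)\geq r$ everywhere; by \eqref{eqn:residue}, this proves the proposition.

If $f\neq0$, write $f=c'f_0$, where $c'\in\calO_C$ and $f_0\in R^{\sharp\circ}$ has non-zero reduction $\bar f_0\in\bar R$. In $R^{\sharp\circ}/p=\bar R\otimes_k\calO_{C^\flat}/p^\flat$, the element $f_0$ is congruent to $\bar f_0\otimes1$ modulo some element of $\m^\flat$. As $Y$ is irreducible, there is an arc $\bar R\to k[[u]]_{\mathrm{perf}}$, centred at $0$, on which $\bar f_0$ is non-zero. Sending $u$ to elements of $\m^\flat$ of small valuation gives points of the residue class of $0$ at which $v(f_0)$ is arbitrarily small. Hence $v(c')\geq r$, as claimed.
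\end{proof}
\end{proposition}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:main}
We have $0<\tau_0<\infty$, and $\iota$ identifies $\Br(N)$ with the disc $\calG(r)$ of radius
\[ r=\int_{L^0}\min(\tau_0,\nu(y))\,dy. \]
Moreover, for $x\in\bbV$,
\[ g(x,1_L)=\begin{cases} v_G(\iota(\sigma(x)))-r,& x\in P,\\ 0,& x\notin P.\end{cases} \]
\begin{proof}
Proposition \ref{prop:integral}(ii) gives $\tau_0\le\tau_1$. Suppose that $0<\tau<\tau_1$, so that $\psi(\tau)<r$. By Proposition \ref{prop:boundary} and Lemma \ref{lem:herbrand}(ii), for each $x\in P^\vee$ there is some $y\in L$ with $(x,y)\in\Lambda_\tau$. If $\Lambda_\tau$ were integral, then $P^\vee$ would be integral, because $L$ is. This would force $P^\vee=P$, contradicting \eqref{eqn:chain}. Therefore $\tau_0=\tau_1$, and $r=\psi(\tau_0)$.

Lemma \ref{lem:herbrand}(ii) now gives $g(x,1_L)=\max(0,v_G(\e_L(x))-r)$. The last assertion follows from \eqref{eqn:iota sigma}, Lemma \ref{lem:glue} and Proposition \ref{prop:disc}(iii).
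\end{proof}
\end{theorem}

\section{Examples}
Throughout this section, $K$, $\pi$, $e_K$ and $C$ are as in the introduction.

\subsection{The formal Brauer group of Artin--Mazur}
Let $X/\calO_K$ be a K3 surface with supersingular special fibre. Recall from \cite{AM} that $\hBr=\hBr(X)$ is the one-dimensional formal group whose value on a nilpotent $\calO_K$-algebra $I$ is $H^2(X,1+\calO_X\otimes I)$. Supersingularity means that multiplication by $p$ on $\hBr$ vanishes modulo $\pi$, or equivalently that all slopes of $H^2_{\mathrm{cris}}(X_k/W(k))$ equal one.

We first specify the data of Section \ref{sec:data}. Let $\mathcal D$ be the prismatic cohomology complex of $X_{\calO_C}$ over $(A,\xi)$, tensored with the Breuil--Kisin twist $A\{1\}$, and let $N=H^2(\mathcal D)$. We use the comparison theorems of \cite{BMS1} and \cite[Theorems 1.8 and 15.3]{BS}. The crystalline cohomology of $X_k$ is torsion-free, so the cohomology groups of $\mathcal D$ are free, and they vanish in odd degrees. The cup product on $N$ is perfect, since it is so modulo $J$. We have
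\[ L=H^2_{\text{\'et}}(X_C,\Z_p(1)),\qquad P=H^2_{\mathrm{cris}}(X_k/W(k))^{\varphi=p}, \]
and condition (b) holds. Modulo $\xi$, the map $\xi F$ is the composite
\begin{equation}\label{eqn:HT}
N\longrightarrow H^2(X_{\calO_C},\calO)\longrightarrow N/\xi N
\end{equation}
of the edge maps of the Hodge and Hodge--Tate spectral sequences. These degenerate for reasons of parity, and their terms are free. So the first map is surjective and the second is split injective. This proves (a), and shows that $\fg$ is the line $H^2(X_C,\calO)$.

\begin{lemma}\label{lem:syntomic}
Let $R=C^\flat$, or $R=C^\flat\langle(s/\varpi)^{1/p^\infty}\rangle$ with $0\neq\varpi\in\m^\flat$. There is an isomorphism
\[ \hBr(R^{\sharp\circ\circ})\simeq J_RN^+/(1-\varphi)J_RN, \]
natural in $R$. For $R=C^\flat$, it carries the obstruction class of a line bundle on $X_k$ with Chern class $x$ to $\pm\sigma(x)$.
\begin{proof}
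Put $\calO=R^{\sharp\circ}$ and $I=R^{\sharp\circ\circ}$, so that $\calO/I$ is perfect. Let $\mathcal K$ be the fibre of the map of syntomic complexes
\[ R\Gamma(X_\calO,\Z_p(1))\to R\Gamma(X_{\calO/I},\Z_p(1)), \]
where $X_\calO$ is $p$-adically completed. We compute $H^3(\mathcal K)$ in two ways.

Let $\mathcal D^1$ be the first step of the Nygaard filtration, that is, the fibre of $\mathcal D\to R\Gamma(X_{\calO_C},\calO)$. By the definition of $\Z_p(1)$ and base change, $\mathcal K$ is the fibre of $F-1\colon\mathcal D^1\otimes J_R\to\mathcal D\otimes J_R$. By \eqref{eqn:HT}, the cohomology of $\mathcal D^1$ is free and vanishes in odd degrees, and $H^2(\mathcal D^1)=N^1:=N\cap F^{-1}N$. Thus
\[ H^3(\mathcal K)=J_RN/(F-1)J_RN^1=J_RN^+/(F-1)J_RN. \]
The second equality holds because $F$ induces a bijection $J_RN/J_RN^1\to J_RN^+/J_RN$.

On the other hand, $R\Gamma(-,\Z_p(1))$ is naturally the derived $p$-completion of $R\Gamma_{\text{\'et}}(-,\Gm)[-1]$; see \cite[Proposition 7.17]{BMS2} and \cite[Theorem 7.5.6]{BL}. So $\mathcal K[1]$ is the derived $p$-completion of
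\[ R\varprojlim_nR\Gamma(X,1+\calO_X\otimes I/p^n\calO). \]
Each $I/p^n\calO$ is a union of nilpotent ideals. Hence this complex has cohomology $1+I$ in degree $0$ and $\hBr(I)$ in degree $2$, and none elsewhere. Since $p^n\hBr(I)\subset\hBr(\pi^nI)$, every system $z_n-pz_{n+1}=a_n$ in $\hBr(I)$ has the unique solution $z_n=\sum_jp^ja_{n+j}$. This says that $\hBr(I)$ is derived $p$-complete, so $H^3(\mathcal K)=\hBr(I)$.

In the two descriptions, the connecting map from $H^2(X_k,\Z_p(1))$ gives $\pm\sigma$ and the obstruction class respectively.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Fix a coordinate on $\hBr$, so that $\Br(N)=\hBr(\m)=\m$ as sets. By Proposition \ref{prop:disc}, the rule $s^\sharp\mapsto[s]b_0$ is a well-defined bijection $\kappa\colon\m\to\m$. Apply Lemma \ref{lem:syntomic} to the tautological element $[s]b_0$ over $C^\flat\langle(s/\varpi)^{1/p^\infty}\rangle$. It shows that, on each closed subdisc, $\kappa$ is given by a convergent series in the $(s^j)^\sharp$, with $j\in\Z[1/p]_{\geq0}$. This series is invariant under $s\mapsto\epsilon s$, so only integer exponents occur.

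Thus $\kappa$ is an analytic bijection of the open unit disc fixing $0$, and so is an invertible power series over $\calO_C$. It follows that
\[ c^{-1}T\circ\iota=c^{-1}f_{b_0}\circ\kappa^{-1} \]
is a coordinate on $\hBr$ over $\calO_C$. As $\iota$ is a homomorphism, the group law in this coordinate is $c^{-1}G^0(cS,cS')$. Theorem \ref{thm:main} gives the value of $v(c)$, proving (i).

A line bundle lifts to $\calO_K/\pi^n$ if and only if its obstruction class in $\hBr(\pi\calO_K)$ vanishes modulo $\pi^n$. In any coordinate, this class has valuation $v_G(\iota(\sigma(x)))-r$, which equals $g(x,1_L)$ by Theorem \ref{thm:main}. This proves (ii).
\end{proof}

Write $V(\tau_0)=V\cap\tG(\tau_0)$, a lattice in $V^0$. By part (i), the torsion subgroup of $\hBr(\m)$ is the finite group $(L+V(\tau_0))/L$. The intersection $L\cap V(\tau_0)$ also has an arithmetic meaning. Suppose that $X$ is defined over the integers of a finite extension $K_1$ of $\Q_p$. Following \cite{ANP}, a class in $\Br(X_{\overline K_1})[p]$ is \emph{geometrically boring} if it has a representative, over a finite extension, whose evaluation map on points is constant over all further finite extensions. Let $d(X)$ be the codimension of the space of such classes. It is shown in \cite[\S1.2]{ANP} that this is the codimension of $(N/p)^{F=1}$ in $L/p$, and that it is positive.

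\begin{corollary}\label{cor:wild}
The number $d(X)$ is the dimension of the image of $L\cap V(\tau_0)$ in $L/pL$.
\begin{proof}
Let $\lambda\in L$ and $y=\lambda/p$. It suffices to show that $\lambda\bmod p$ lies in $N/p$ if and only if $(y,L\cap V(\tau_0))\subset\Z_p$. The forward implication is Proposition \ref{prop:integral}(i).

Conversely, assume the second condition. Multiplication by $p$ is a finite \'etale Galois cover from the disc $\e_L(p^{-1}\tG(\tau_0))$ to $\calG(r)$, and the character $(\lambda,\cdot)$ is trivial on its kernel. So this character has an analytic $p$-th root on $\calG(r)$. Let $b\in N$, and put $a=\mu(\lambda,b)\in A$. Composing with $E_b$, we see that $E_{(\lambda,b)}$ is a $p$-th power in $1+S\calO_C[[S]]$. By the theory of the Artin--Hasse exponential, the Witt vector with ghost components $\theta\varphi^i(a)$ therefore lies in $pW(\calO_C)$.

The map $A\to W_n(\calO_C)$ with these ghost components is surjective, with kernel generated by $\xi\xi_{-1}\cdots\xi_{1-n}$ \cite[\S3]{BMS1}. So $a\bmod p$ has valuation at least $1+p^{-1}+\dots+p^{1-n}$ for every $n$, and hence $a\in(p,\mu)$. Thus $(\lambda,b)\bmod p$ lies in $\calO_{C^\flat}$ for all $b\in N$, and $\lambda\bmod p$ lies in $N/p$.
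\end{proof}
\end{corollary}

\subsection{Special divisors on GSpin Shimura varieties}
Let $\mathcal A$ be a $p$-divisible group over $\calO_K$, and let $H=(T_p\mathcal A)^\vee$. Let $L\subset\End(H)$ be a Galois-stable submodule on which $yy'+y'y=(y,y')$ is a perfect $\Z_p$-valued form. Assume that $V=L[1/p]$ has Hodge--Tate weights $-1,0,\dots,0,1$, with $\pm1$ occurring once each, and that all slopes of $D_{\mathrm{cris}}(V)$ are zero. An endomorphism of $\mathcal A_k$ is \emph{special} if its crystalline realization lies in $D_{\mathrm{cris}}(V)$. These conditions hold for the Kuga--Satake $p$-divisible group at any $\calO_K$-point, with supersingular reduction, of the GSpin Shimura variety of a lattice that is self-dual at $p$; see \cite[\S4]{AGHM}.

Let $\mathfrak S=W(k)[[u]]$, and let $\calE$ be the Eisenstein polynomial of $\pi$. Kisin's tensor functor \cite[Theorem 1.2.1]{Kisin} attaches Breuil--Kisin modules $\fM$ and $\fN$ to $H$ and $L$. We use the following theorem of Lau \cite[Corollary 5.4 and Theorem 6.6]{Lau}, in the form given in \cite[\S1]{KM}: for all $p$ and all $n\geq1$, the endomorphisms of $\mathcal A$ over $\calO_K/\pi^n$ correspond, compatibly in $n$, to the endomorphisms of $\fM/u^n$ that commute with Frobenius.

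The map $\fN\to\End(\fM)$ satisfies the Clifford relation for a perfect form. So it is injective modulo the maximal ideal of $\mathfrak S$, and $\fN$ is a direct summand. We set $N=\fN\otimes_{\mathfrak S}A$, via $u\mapsto[\pi^\flat]$. Its \'etale lattice is $L$, condition (b) holds, and $P$ is the group of special endomorphisms.

We check (a). Let $D=\varphi^*\fM/\calE$, with its Hodge filtration. In suitable bases, the Frobenius $\varphi^*\fM\to\fM$ is block diagonal with entries $1$ and $\calE$. Hence $F\fN\subset\calE^{-1}\fN$, and the polar part of $F$ is the map
\[ \varphi^*\fN/\calE\longrightarrow\Hom(\Fil^1D,D/\Fil^1D), \]
followed by a split injection into $\End(\fM/\calE)$. It has rank one, by the assumption on the weights. Choose a primitive vector $y\in\varphi^*\fN/\calE$ spanning $\Fil^1D_{dR}(V)$, and $y'$ with $(y,y')=1$. Since $y$ kills $\Fil^1D$, we have $yy'=1$ on $\Fil^1D$. So the image of $y'$ is non-zero modulo $\pi$, which proves (a).

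\begin{theorem}\label{thm:gspin}
A special endomorphism $x$ of $\mathcal A_k$ lifts to $\calO_K/\pi^n$ if and only if $n\le e_K\cdot g(x,1_L)$.
\begin{proof}
Put $\fN^+=\fN+F\fN$. By Lau's theorem, $x$ lifts to $\calO_K/\pi^n$ if and only if it has a lift $f\in\End(\fM)$ with $(F-1)f\in u^n\calE^{-1}\End(\fM)$. Consider the image of such an $f$ in $\End(\fM)/\fN$. It is divisible by $u$, and if it is divisible by $u^j$, then the congruence shows that it is divisible by $u^{\min(n,pj)}$. So we may take $f\in\fN$. As $\calE^{-1}\fN/\fN^+$ has no $u$-torsion, the condition becomes
\[ (F-1)f=u^nb,\qquad b\in\fN^+. \]
Then $\sigma(x)=[\pi^\flat]^nb$, so $g(x,1_L)\geq n/e_K$ by Proposition \ref{prop:disc}(ii) and Theorem \ref{thm:main}.

Suppose now that $x$ lifts modulo $\pi^n$ but not modulo $\pi^{n+1}$. If $b$ were congruent modulo $u\fN^+$ to some $f'\in\fN$, then $f+u^nf'$ would give a lift modulo $\pi^{n+1}$. So $b$ generates $\fN^+/\fN$, and the same two results give $g(x,1_L)=n/e_K$.
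\end{proof}
\end{theorem}

By the Serre--Tate theorem, we obtain the following intersection formula. If $z$ is an $\calO_K$-point of the Shimura variety as above, and is not contained in the special divisor $\mathcal Z(m)$, then
\begin{equation}
\operatorname{length}\,z^*\mathcal Z(m)=e_K\sum_{x\circ x=m}g(x,1_L),
\end{equation}
where $x$ runs over the special endomorphisms of the Kuga--Satake abelian variety at the closed point.

\begin{remark}
As a check on the normalizations, consider the canonical lifting of a supersingular elliptic curve with an action of $\Z_{p^2}$, and let $L$ be the endomorphism ring of its Tate module. Here $G^0$ is the Lubin--Tate group of $\Q_{p^2}$, and $(\bbV+V)\cap\tG(0)$ is the quaternion division algebra, with $L^0=\Z_{p^2}$. We have
\[ \nu=\frac{p^2}{p^2-1}\,|\mathrm{Nrd}|^{-1},\qquad\tau_0=\frac p{p^2-1}. \]
Let $x$ be a conjugate-linear endomorphism whose norm has valuation $2a+1$. Each shell $p^i\Z_{p^2}^\times$ with $0\le i\le a$ contributes $1$ to $\int_{L^0}\nu(x-y)\,dy$, and the remaining ball contributes $\tau_0$. So $g(x,1_L)=a+1$, in agreement with Gross's formula \cite{Gross}. \hfill$\diamond$
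\end{remark}

\end{document}
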